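\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\fn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Proof}{\noindent{\bf Proof} - }
\newcommand{\Halmos}{\hfill\rule{4pt}{10pt}\par\medskip}

\begin{document}

\title{Universal Current Algebra in 1D Ground States\\ at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
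\maketitle

\begin{abstract}
We consider ergodic ground states of translation invariant chains with
short-range interactions, such as the extended Hubbard model, at any coupling
and filling. Neither integrability nor scale or Lorentz invariance is assumed.
The density response always has a scaling limit, which is a superposition of
sound modes with total weight equal to the Drude weight. At fixed time the
rescaled current is the sum of two chiral free boson currents. If the
susceptibilities are finite, in the sense of a quadratic bound on the energy
gained from a slowly varying potential, the charge and spin densities converge
to independent $U(1)$ and $SU(2)$ current algebras, and the level of the latter
is an integer. At level one the Luttinger liquid relation for the spin holds,
and so does Spin-Charge separation in real time.
\end{abstract}

\tableofcontents

\section{Main Results}

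\subsection{Introduction}

According to Haldane's {\it Luttinger liquid conjecture} \cite{Ha}, every
compressible one dimensional conductor behaves at large distances like the model
solved by Mattis and Lieb \cite{ML}. Its density should be a sum of right and
left moving free bosons, and its response should be fixed by a few numbers
obeying universal relations. With spin there is a further prediction, based on
non abelian bosonization \cite{Wit,AH}. The spin density should decouple from the
charge and generate two $SU(2)$ current algebras of {\it integer level}. None of
this is supposed to need a weak interaction.

The rigorous results on lattice models require a small parameter or an exact
solution. Benfatto, Falco and Mastropietro \cite{BFM,BFM2}, whose work is our
starting point, proved the universal relations for the weakly repulsive extended
Hubbard model away from half filling, by Renormalization Group methods and Ward
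Identities. They also obtained an approximate Spin-Charge separation, and asked
whether Haldane's relation has a counterpart for spin transport. Weakly
interacting spinless chains are treated in \cite{BM,MP}, and the large scale real
time response of free fermions in \cite{PS}. At strong coupling one has the Bethe
ansatz \cite{LW}, which gives little access to correlations. The Gaussian scaling
limit of the integrable six-vertex model with $-1\le\Delta\le-1/2$ was obtained
only recently \cite{DKLM}.

Model independent arguments have a different scope. In continuum field theory,
Lorentz and scale invariance determine the commutators of chiral fields
\cite{LM}. Lorentz invariance is dropped in \cite{HS,Si}, but exact scale
invariance and a discrete spectrum of dimensions are then assumed. For lattice
chains, linearized Euler equations are derived in \cite{Do} in states with good
clustering, such as thermal ones.

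In this paper the current algebra is derived directly from the lattice, at any
coupling. The inputs are the conservation laws, the positivity of the energy and
the Lieb--Robinson bound. They force the two-point function to become scale
invariant. The modular theory of von Neumann algebras then turns this information
on the two-point function into a splitting of the {\it operators} into right and
left moving parts.

We do not prove the whole conjecture. Our class contains insulators and systems
with several bands, and we do not decide which models conduct, or how many sound
modes they have. The exponents of the oscillating correlations are not studied.
Theorems \ref{th1} and \ref{th2} are unconditional. Theorems \ref{th3} and
\ref{th4} assume finite susceptibility, which we verify for the models of
Proposition \ref{pr5} but not for the doped repulsive Hubbard model.

\subsection{Models and physical observables}

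Each site of $\Z$ carries finitely many fermionic modes, or a finite spin.
Observables are even in the fermions. The Hamiltonian $H=\sum_X\Phi(X)$ includes
the chemical potential, is translation invariant, and satisfies
$\sum_{X\ni0}e^{\gamma\,{\rm diam}X}\|\Phi(X)\|<\infty$ for some $\gamma>0$.
There is an on-site charge $q^0_x$. In statements about spin there are also
on-site operators $q^1_x,q^2_x,q^3_x$ with
$[q^a_x,q^b_x]=i\epsilon^{abc}q^c_x$, where $\epsilon^{abc}=0$ if an index is $0$.
Each $\Phi(X)$ commutes with $\sum_{x\in X}q^a_x$. The main example is
\begin{equation}\label{hub}
H=-\tau\sum_{x,\sigma}(a^+_{x,\sigma}a^-_{x+1,\sigma}+{\rm h.c.})-\mu\sum_x q^0_x
+\sum_{x,y}V(x-y)q^0_xq^0_y+J\sum_x\sum_{a=1}^3q^a_xq^a_{x+1},
\end{equation}
where $\tau\ge0$, $q^0_x=n_x-1$, $(q^1_x,q^2_x,q^3_x)$ is the electron spin, and
$V$ is even and decays exponentially.

A {\it ground state} is a state of the infinite chain with
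$\omega(A^*[H,A])\ge0$ for all local $A$. We only consider translation invariant
ones. They are averages of {\it ergodic} ground states, that is of those which are
extremal among translation invariant states \cite{BR}. In the GNS space
$\HH_\omega$ we have a vacuum $\Omega_\omega$, an energy $H_\omega\ge0$ and a
momentum $P_\omega$, and we put
$$A(x,t)=e^{i(H_\omega t-P_\omega x)}Ae^{-i(H_\omega t-P_\omega x)}.$$
If $\omega$ is ergodic, the only vectors with $P_\omega=0$ are the multiples of
$\Omega_\omega$.

The density $\rho^a$ and the current $j^a$ are obtained from $q^a_0$ and
$-i[H,\sum_{y\le0}q^a_y]$ by subtracting the expectations. They satisfy
\begin{equation}\label{cont}
\partial_t\rho^a(x,t)=j^a(x-1,t)-j^a(x,t).
\end{equation}
The {\it response function} at imaginary frequency $p_0>0$ and the {\it Drude
weight} are
\begin{align}
R_a(p,p_0)&=i\int_0^\infty dt\,e^{-p_0t}\sum_xe^{-ipx}
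\omega([\rho^a(x,t),\rho^a]),\\
D_a&=\lim_{p_0\to0}\lim_{p\to0}\frac{p_0^2}{p^2}R_a(p,p_0).
\end{align}
For $\phi=\rho^a$ or $j^a$, an integer $\ell\ge1$, and Schwartz functions $u$ on
$\R$ and $f$ on $\R^2$, the rescaled observables are
\begin{equation}
\phi_\ell(u)=\sum_xu(x/\ell)\,\phi(x,0),\qquad
\phi_\ell(f)=\sum_x\int dt\,f(x/\ell,t)\,\phi(x,\ell t).
\end{equation}
No normalizing factor is inserted. Our Fourier transforms are
$\hat u(p)=\int e^{-ipx}u$ and $\hat f(p,E)=\int e^{i(Et-px)}f$.

\subsection{The response function}

\begin{theorem}\label{th1}
In every translation invariant ground state there is, for each $a$, a positive
measure $\nu_a$ on $\R$, with compact support and total mass $D_a$, such that for
all $p\in\R$ and $p_0>0$
\begin{equation}\label{resp}
\lim_{\ell\to\infty}R_a(p/\ell,p_0/\ell)=\int\nu_a(ds)\,\frac{p^2}{p_0(p_0+isp)}.
\end{equation}
\end{theorem}

The variable $s$ is a sound velocity. If $\nu_a$ is even, as it is in a
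reflection invariant state, the integrand can be replaced by $p^2/(p_0^2+s^2p^2)$,
the response of the Luttinger model. Several velocities do occur, for instance for
free fermions with four Fermi points.

\subsection{Bosonization of the current}

Let $\TT$ be the space of complex functions on $\R$ which are in $L^2$ with all
their derivatives. We say that fields $\phi_\pm(u)$, $u\in\TT$, are in the {\it
chiral vacuum} $\Omega$ if
\begin{equation}\label{vac}
\phi_\pm(u)\Omega=0\qquad\hbox{whenever $\hat u(p)=0$ for $\pm p>0$.}
\end{equation}

\begin{theorem}\label{th2}
Let $\omega$ be an ergodic ground state and $j=j^0$.
\begin{enumerate}
\item Every sequence $\ell\to\infty$ has a subsequence along which all the
correlations $\omega(j_\ell(f_1)\cdots j_\ell(f_n))$ converge. The limit field is
a sum $j_++j_-$, where $j_+$ and $j_-$ commute at all space-time points. Both can be
restricted to a fixed time. There they satisfy \eqref{vac} and
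\begin{equation}\label{ccr}
[j_\pm(u),j_\pm(w)]=\pm i\int_{\pm s>0}|s|\,\nu_0(ds)\int u'w\,dx .
\end{equation}
In particular the fixed time correlations are Gaussian and do not depend on the
subsequence.
\item Suppose that the restriction of $\nu_0$ to $\pm s>0$ is carried by one point
$v_\pm$. Then $j_\pm(x,t)=j_\pm(x-v_\pm t,0)$, and all the real time correlations
converge as $\ell\to\infty$ to those given by the Wick rule.
\end{enumerate}
\end{theorem}

By the second part, a chain with the linear response of the Luttinger model has
all its current correlations too. At weak coupling this form of the response is
proved in \cite{BFM,BFM2}. Since $\nu_0$ is affine in $\omega$, the second part
applies to almost every ergodic component of the state constructed there.

\subsection{Current algebra and Spin-Charge separation}

We say that $\rho^a$ has {\it finite susceptibility} if there is $\chi_a<\infty$
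such that, for every real Schwartz function $u$,
\begin{equation}\label{S}
\liminf_{\ell\to\infty}\ \inf{\rm spec}\,\big(\ell H_\omega+\rho^a_\ell(u)\big)
\ge-\frac{\chi_a}2\int u^2dx .
\end{equation}
In words, a potential of width $\ell$ and height $1/\ell$ lowers the energy by at
most $O(1/\ell)$. A condition of this kind is needed to exclude, for example,
ferromagnets. Define
\begin{equation}\label{Kk}
K=\frac\pi2\int\frac{\nu_0(ds)}{|s|},\qquad k=2\pi\int\frac{\nu_3(ds)}{|s|}.
\end{equation}

\begin{theorem}\label{th3}
Let $\omega$ be an ergodic ground state. Suppose that \eqref{S} holds for
$a\in I$, where $I$ is $\{0\}$, $\{1,2,3\}$ or $\{0,1,2,3\}$.
\begin{enumerate}
\item If $0\in I$, then $K$ is finite. If $3\in I$, then $k$ is a non-negative
integer.
\item There are two commuting families of fields $\rho^a_+$, $\rho^a_-$, $a\in I$,
satisfying \eqref{vac} and
\begin{equation}\label{KM}
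[\rho^a_\pm(u),\rho^b_\pm(w)]=i\epsilon^{abc}\rho^c_\pm(uw)
\pm i\delta^{ab}g_a\int u'w\,dx,
\end{equation}
with $g_0=K/\pi$ and $g_1=g_2=g_3=k/4\pi$, such that the following holds. For real
Schwartz functions $u^r_a$, put $A^r_\ell=\sum_{a\in I}\rho^a_\ell(u_a^r)$ and
$A^r=\sum_{a\in I}[\rho^a_+(u^r_a)+\rho^a_-(u^r_a)]$. Then
\begin{equation}\label{conv}
\lim_{\ell\to\infty}\omega\big(e^{iA^1_\ell}\cdots e^{iA^n_\ell}\big)
=\big\la\Omega,e^{iA^1}\cdots e^{iA^n}\Omega\big\ra .
\end{equation}
\end{enumerate}
\end{theorem}

The right side of \eqref{conv} depends on the model only through $K$ and $k$. The
charge fluctuations are Gaussian,
$$\lim_{\ell\to\infty}\omega\big(e^{i\rho^0_\ell(u)}\big)
=\exp\Big(-\frac K{4\pi^2}\int|p|\,|\hat u(p)|^2dp\Big),$$
and they are independent of the spin fluctuations. The latter are those of the
currents of the $SU(2)$ Wess--Zumino--Witten model at level $k$. For the free
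Hubbard chain \eqref{Kk} gives $K=k=1$. An interaction may change $K$
continuously, but $k$ can only jump.

\subsection{The Luttinger liquid relations}

Under \eqref{S} we put $\kappa_a=\int s^{-2}\nu_a(ds)$. This is the static
susceptibility of the scaling limit, that is the limit of \eqref{resp} as
$p_0\to0$.

\begin{theorem}\label{th4}
Assume the hypotheses of Theorem \ref{th3}. For the indices in $I$ the following
holds.
\begin{enumerate}
\item One has $\kappa_a\le\chi_a$ and
\begin{equation}\label{ineq}
D_0\kappa_0\ge(2K/\pi)^2,\qquad D_3\kappa_3\ge(k/2\pi)^2 .
\end{equation}
If $D_a>0$, equality holds exactly when $\nu_a$ is carried by two points $\pm v$,
and then $v^2=D_a/\kappa_a$.
\item Either $D_3=0$ or $D_3\kappa_3\ge1/4\pi^2$. If $0<D_3\kappa_3<1/\pi^2$, then
$k=1$.
\item If $k=1$, then $\nu_3$ is carried by two points $v_-<0<v_+$. The limit
\eqref{conv} remains true with the spin densities taken at arbitrary times $\ell t$
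in separate factors, and $\rho^a_\pm(x,t)=\rho^a_\pm(x-v_\pm t)$ for $a=1,2,3$. In
every scaling limit, the real time correlations of densities and currents factorize
into a spin part and a charge part. In a reflection invariant state
$v_+=-v_-=v_s$, and
\begin{equation}
D_3=\frac{v_s}{2\pi},\qquad\kappa_3=\frac1{2\pi v_s},\qquad v_s^2=D_3/\kappa_3 .
\end{equation}
\end{enumerate}
\end{theorem}

So the product $D_3\kappa_3$ has a universal gap above zero, and a crude upper
bound on it is enough to give an exact result. Known Gaussian domination
inequalities provide \eqref{S}, and such bounds, in non solvable models far from
weak coupling.

\begin{proposition}\label{pr5}
Let $\omega$ be almost any ergodic component of a limit of zero temperature Gibbs
states of \eqref{hub} on even rings, with the boundary conditions of Appendix
\ref{appA}.
\begin{enumerate}
\item Suppose that $\mu=0$, $J\ge0$, $V(1)\ge0$ and $V(x)=0$ for $|x|\ge2$, with
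$V(0)$ arbitrary. Then \eqref{S} holds with $\chi_0=1/(8V(1))$ if $V(1)>0$, and with
$\chi_{1,2,3}=1/(4J)$ if $J>0$. If $J>5\tau$, then $k\le1$.
\item Suppose that $J=0$ and $\sum_xV(x)e^{ipx}\le-U/2<0$ for all $p$, with $\mu$
arbitrary. Then \eqref{S} holds with $\chi_{1,2,3}=1/(4U)$. If $U>\pi\tau$, then
$D_3=0$.
\end{enumerate}
The bound \eqref{S} with $\chi_{1,2,3}=1/(4J)$ holds in the same sense for the
Heisenberg antiferromagnet of any spin.
\end{proposition}

\subsection{Contents of the paper}

\begin{enumerate}
\item In \S\ref{sec2} we prove Theorem \ref{th1}. A Drude weight can be defined
along every tilted space-like line, and these weights determine the scaling limit
by analytic continuation. We also derive energy bounds which control all the higher
correlations.
\item In \S\ref{sec3} we construct the scaling limits. The modular group of a half
line dilates the right movers and contracts the left movers. Together with the
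translations it generates {\it separate} translations of the two, and these split
the fields.
\item In \S\ref{sec4} we compute the equal time commutators. The main point is that
the Schwinger terms are numbers; this is deduced from the ergodicity of the lattice
state.
\item In \S\ref{sec5} we prove Theorems \ref{th2}--\ref{th4}, and in Appendix
\ref{appA} Proposition \ref{pr5}.
\end{enumerate}

\section{Two-Point Functions and Energy Bounds}\label{sec2}

We omit the index $a$ when it is fixed. If $A$ and $B$ are densities or currents,
the Lieb--Robinson bound (see \cite{BR}, and \cite{NSY} for fermions) gives, in a
suitable unit of time,
\begin{equation}\label{LR}
\|[A(x,t),B]\|\le Ce^{-\alpha(2|x|-|t|)},\qquad\alpha>0 .
\end{equation}
We use this unit from now on.

\subsection{Proof of Theorem \ref{th1}}

Let $\Sigma(dp,dE)$ be the joint spectral measure of $(P_\omega,H_\omega)$ in the
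vector $\rho\,\Omega_\omega$, and let $\check\Sigma$ be its reflection through the
origin. Then
$$G(x,t):=i\partial_t\,\omega([\rho(x,t),\rho])
=\int e^{i(px-Et)}|E|\,(\Sigma+\check\Sigma)(dp,dE)$$
is positive definite. By \eqref{cont} and \eqref{LR}, the function
$\hat G(p,t)=\sum_xe^{-ipx}G(x,t)$ is analytic and bounded by $Ce^{\alpha|t|}$ for
$|{\rm Im}\,p|\le\alpha$, and it vanishes at $p=0$. For real $p$ it is positive
definite in $t$, so that $|\hat G(p,t)|\le\hat G(p,0)\le Cp^2$. Hence
$$\hat F(p,t):=\frac{\hat G(p,t)}{2-2\cos p}=\sum_xe^{-ipx}F(x,t)$$
is analytic in the same strip and uniformly bounded for real $p$. The three lines
theorem and a shift of contour give
\begin{equation}\label{Fb}
|\hat F(p,t)|\le Ce^{|t|\,|{\rm Im}\,p|},\qquad|F(x,t)|\le Ce^{-\alpha(|x|-|t|)} .
\end{equation}
For real $p$ we have $\hat F(p,t)=\int e^{-iEt}\sigma_p(dE)$, with positive measures
$\sigma_p$ of bounded mass, and
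\begin{equation}\label{Ssig}
|E|\,(\Sigma+\check\Sigma)(dp,dE)=(2-2\cos p)\,\sigma_p(dE)\frac{dp}{2\pi}.
\end{equation}

For $|\beta|<1$ the function $F(x,t+\beta x)$ is again positive definite and
exponentially summable in $x$. Therefore
\begin{equation}\label{tilt}
\sum_xe^{-ipx}F(x,t+\beta x)=\int e^{-iEt}\sigma^\beta_p(dE),
\end{equation}
with positive measures $\sigma_p^\beta$ which are weakly continuous in $p$. The
measure $\sigma^\beta_p(dE)dp$ is the image of $\sigma_p(dE)dp$ under
$(p,E)\mapsto(p-\beta E,E)$. We call $D(\beta)=\sigma_0^\beta(\{0\})$ the {\it
tilted Drude weight}.

Consider now
$$L_\ell(p,z)=\int_0^\infty e^{-zt}\hat F(p/\ell,\ell t)\,dt .$$
By \eqref{Fb}, on each compact subset of the convex domain
${\rm Re}\,z>|{\rm Im}\,p|$ these functions are analytic and uniformly bounded for
large $\ell$. For $z>0$ and $\eta=z/\ell$,
$$zL_\ell(i\beta z,z)=\eta\sum_x\int_0^\infty e^{-\eta(t-\beta x)}F(x,t)\,dt
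=\int\frac{\eta\,\sigma_0^\beta(dE)}{\eta+iE}+O(\eta).$$
In the last step we moved the lower limit of integration from $0$ to $\beta x$, which
costs $O(\eta)$ by \eqref{Fb}. The right side tends to $D(\beta)$. The points
$(i\beta z,z)$ fill an open subset of $i\R\times\R$, which is a set of uniqueness for
analytic functions. By Vitali's theorem $L_\ell$ converges on the whole domain to a
function $L$, homogeneous of degree $-1$. (This is akin to the Carath\'eodory theorem
on the bidisk \cite{AMY}.)

Since $L_\ell(1,z)=\int\sigma_{1/\ell}(dE)/(z+i\ell E)$, there is a finite positive
measure $\nu$ with $L(1,z)=\int\nu(ds)/(z+is)$. For $|z|>1$ and ${\rm Re}\,z>0$ we have
$L(1,z)=L(1/z,1)/z$, and $L(i\beta,1)=D(\beta)$ is real. So ${\rm Re}\,L(1,z)$ extends
continuously by zero to $z=iy$, $|y|>1$. By Stieltjes inversion, $\nu$ is carried by
$[-1,1]$. Homogeneity and analyticity then give
\begin{equation}\label{Dbeta}
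L(p,z)=\int\frac{\nu(ds)}{z+isp},\qquad D(\beta)=\int\frac{\nu(ds)}{1-\beta s}.
\end{equation}
An integration by parts shows that
$R(p,p_0)=(2-2\cos p)\,p_0^{-1}\int\sigma_p(dE)/(p_0+iE)$. This gives \eqref{resp} and
$D=D(0)=\nu(\R)$.\Halmos

The convergence of the Stieltjes transforms also implies that, for real $p$ and
$g\in C_0(\R)$,
\begin{equation}\label{vague}
\lim_{\ell\to\infty}\int g(\ell E)\,\sigma_{p/\ell}(dE)=\int g(sp)\,\nu(ds).
\end{equation}

\subsection{Energy bounds}

From now on $\omega$ is ergodic. We put
$$H_\ell=\ell H_\omega,\quad N_\ell=1+H_\ell,\quad\dot A=i[H_\ell,A],\quad
\fn{A}=\|N_\ell^{-1/2}AN_\ell^{-1/2}\| .$$
For any $N\ge1$, the identity $N^rA=\sum_i\binom ri{\rm ad}_N^i(A)N^{r-i}$ and
interpolation give
\begin{equation}\label{sob}
\|N^mAN^{-m-1}\|\le C_r\sum_{i=0}^r\|N^{-1/2}{\rm ad}_N^i(A)N^{-1/2}\|,
\qquad-\tfrac12\le m\le r-\tfrac12 .
\end{equation}

\begin{lemma}\label{lmE}
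Let $w$ be a real summable sequence and $j[w]=\sum_xw_xj(x,0)$. Then
\begin{equation}\label{jb}
\fn{j[w]}\le C\ell^{-1/2}\|w\|_2 .
\end{equation}
If $\phi$ is a current, or a density satisfying \eqref{S}, then $\fn{\phi_\ell(u)}$ and
$\|N_\ell^m\phi_\ell(f)N_\ell^{-m-1}\|$, $m\ge0$, are bounded by Schwartz seminorms
of $u$ and $f$, uniformly in $\ell$. Moreover
$\limsup_\ell\fn{\phi_\ell(u)}\le C\|u\|_{L^2}$.
\end{lemma}

\Proof We use the twist of \cite{LSM}. Suppose that $w$ has finite support and zero sum,
and put $Q=\sum_xq_x\sum_{y\ge x}w_y$. In $e^{-iQ}\Phi(X)e^{iQ}$ only the differences of
the coefficients of $Q$ inside $X$ matter. Expanding to second order we get
$$0\le e^{-iQ}H_\omega e^{iQ}\le H_\omega-j[w]+C\|w\|_2^2 .$$
For any $w$ of finite support, subtract $n^{-1}\sum_yw_y$ on $n$ consecutive sites. As
$n\to\infty$ the correction tends to zero in $\ell^2$, and the corresponding average of
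$j$ tends strongly to zero by ergodicity. By continuity
$\pm j[w]\le H_\omega+C\|w\|_2^2$ for all summable $w$. Normalizing $\|w\|_2^2=1/\ell$
gives \eqref{jb}.

For a density, \eqref{S} applied to $\pm u/\|u\|_{L^2}$ gives the bound on the
$\limsup$. The Banach--Steinhaus theorem gives a uniform seminorm. Finally
$\dot\phi_\ell(f)=-\phi_\ell(\partial_tf)$, so that \eqref{sob} applies.\Halmos

\subsection{The one-particle space}\label{sec23}

Let
\begin{equation}
\KK^a=L^2\Big(\{(p,s):ps>0\},\ \frac{|p|\,dp}{2\pi}\,\frac{\nu_a(ds)}{|s|}\Big).
\end{equation}
We associate with $\phi^a(f)$ the function
\begin{equation}\label{onep}
\xi_f(p,s)=s^n\hat f(p,sp),\qquad n=0\ \hbox{for $\phi=\rho$},\quad n=1\
\hbox{for $\phi=j$}.
\end{equation}

\begin{lemma}\label{lmK}
For fixed $a$, the scalar products of the vectors $j_\ell(f)\Omega_\omega$ converge to
those of the functions \eqref{onep}. If \eqref{S} holds, the vectors
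$\rho_\ell(f)\Omega_\omega$ and $\rho_\ell(u)\Omega_\omega$ can be included, the latter
with the function $\hat u(p)$. In that case $\omega$ is invariant under the group generated
by $\sum_xq_x$, and
\begin{equation}\label{bal}
\int\frac{\nu(ds)}{s^2}\le\chi,\qquad
\int_{s>0}\frac{\nu(ds)}{|s|}=\int_{s<0}\frac{\nu(ds)}{|s|}=g_a .
\end{equation}
\end{lemma}

\Proof By \eqref{cont},
$(e^{iP_\omega}-1)j\,\Omega_\omega=iH_\omega\rho\,\Omega_\omega$. By ergodicity neither
$j\,\Omega_\omega$ nor $\rho\,\Omega_\omega$ has weight at $p=0$. So, by \eqref{Ssig}, the
spectral measure of $j\,\Omega_\omega$ is
\begin{equation}\label{jspec}
1_{E>0}\,E\,\sigma_p(dE)\,dp/2\pi .
\end{equation}
The first claim follows from Poisson summation, \eqref{vague} and dominated convergence.

Assume \eqref{S}. For $\delta>0$ put
$\psi=(H_\ell+\delta)^{-1}\rho_\ell(u)\Omega_\omega$. By Lemma \ref{lmE},
$\|N_\ell^{1/2}\psi\|$ is bounded. Test \eqref{S} for $\lambda u$ on
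$\Omega_\omega-\lambda\psi$, and let first $\ell\to\infty$, then $\lambda\to0$. We get
$$\limsup_\ell\|(H_\ell+\delta)^{-1/2}\rho_\ell(u)\Omega_\omega\|^2
\le\tfrac12\chi\|u\|_{L^2}^2 .$$
Use \eqref{Ssig}, the inequality $E(E+\delta)\le(E+\delta)^2$ and \eqref{vague}, and let
$\delta\to0$. This gives the first part of \eqref{bal}, and in particular $\nu(\{0\})=0$.
The same bound shows that the weight of $\rho_\ell(u)\Omega_\omega$ on $H_\ell\le\delta$ is
asymptotically $O(\delta)$. Moreover $\|H_\ell^{1/2}\rho_\ell(u)\Omega_\omega\|$ is bounded
by \eqref{Ssig}. So \eqref{vague} applies to the densities too.

The second part of \eqref{bal} is the limit of $\omega([\rho_\ell(u),\rho_\ell(w)])=0$,
together with \eqref{Kk}. Finally, let $A$ be local and $u=1$ near $0$. For large $\ell$,
$|\omega([\sum_xq_x,A])|\le2\|A\|\,\|\rho_\ell(u)\Omega_\omega\|$. A logarithmic cut-off
makes $\int|p||\hat u|^2$ as small as we wish, which proves the invariance.\Halmos

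Let $\FF$ be the family consisting of $j^0$ and of $\rho^a,j^a$ for $a\in I$. For Theorem
\ref{th2} we take $I=\emptyset$. If $3\in I$, then $\omega$ is $SU(2)$ invariant by Lemma
\ref{lmK}. Hence $\nu_1=\nu_2=\nu_3$, and two-point functions with different indices vanish.
We put $\KK=\bigoplus_a\KK^a$, the sum being over the indices occurring in $\FF$. It splits
as $\KK_+\oplus\KK_-$ according to the sign of $s$.

\section{Chiral Splitting of the Scaling Limit}\label{sec3}

\subsection{The limit fields}

By Lemma \ref{lmE} the correlations of the $\phi_\ell(f)$, $\phi\in\FF$, are equicontinuous
tempered distributions. So every sequence has a subsequence along which they all converge.
Fix one, and a free ultrafilter on it. Let $\widetilde\HH$ be the Hilbert space of bounded
sequences in $\HH_\omega$ modulo null sequences, the scalar product being the limit along
the ultrafilter. (For a general theory of such limits see \cite{BV}.)

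Polynomials in the $\phi_\ell(f)$ applied to $\Omega_\omega$ define a subspace
$\DD\subset\widetilde\HH$. We call $\HH$ its closure. On $\HH$ we have a vacuum $\Omega$,
fields $\phi(f)$ and strongly continuous translations $U(x,t)=e^{i(Ht-Px)}$ with $H\ge0$.
From here to the end of \S\ref{sec5}, $H$ denotes this generator, and $N=1+H$. By Lemma
\ref{lmK}, the closed span of the vectors $\phi(f)\Omega$ is $\KK$.

The domain $\DD$ is invariant under $U$, hence it is a core for all powers of $N$. Lemma
\ref{lmE} gives
\begin{equation}\label{Hb}
\|N^m\phi(f)N^{-m-1}\|\le C_m(f),\qquad
\|N^{-1/2}\phi(f)N^{-1/2}\|\le C\int\|f(\cdot,t)\|_{L^2}\,dt .
\end{equation}
So the fields extend to $C^\infty(H)$ and preserve it.

We shall use Nelson's commutator theorem \cite[\S X.5]{RS}: if a symmetric $A$ and
$i[N,A]$ are both bounded by multiples of $N$ as forms, then $A$ is essentially
self-adjoint on every core of $N$. It applies to $\phi(f)$ for real $f$.

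\begin{lemma}\label{lmexp}
Let $A_\ell$ be self-adjoint operators on $\HH_\omega$. Suppose that, applied to the
polynomial sequences, they induce an essentially self-adjoint operator $A:\DD\to\HH$. Then
the sequence $e^{iA_\ell}$ acts on $\HH$ as $e^{iA}$.
\end{lemma}

\Proof The sequence $(A_\ell\pm i)^{-1}$ maps $(A\pm i)\psi$ to $\psi$ for $\psi\in\DD$. So
it acts on $\HH$ as $(A\pm i)^{-1}$. By the Stone--Weierstrass theorem $g(A_\ell)$ acts as
$g(A)$ for all $g\in C_0(\R)$. Apply this to $g(\lambda)$ and to $e^{i\lambda}g(\lambda)$.
\Halmos

Consider the wedges $W_x=\{(y,t):y-x>|t|\}$ and $W_x'=\{(y,t):x-y>|t|\}$. A test function
{\it in} a wedge $W$ is an element of $C_c^\infty(W)$, and $\PP(W)$ is the algebra generated
by the corresponding fields. Let $M_x$ and $\widetilde M_x$ be the von Neumann algebras
generated by the $e^{i\phi(f)}$ with real $f$ in $W_x$ and in $W_x'$, respectively. By
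\eqref{LR} and Lemma \ref{lmexp}, $\PP(W_x)$ commutes with $\PP(W_x')$, and $M_x$ with
$\widetilde M_x$.

We have no relativistic spectrum condition, so the following Reeh--Schlieder property needs
a proof.

\begin{lemma}\label{lmRS}
For every $x$, the space $\PP(W_x')\Omega$ is dense in $C^\infty(H)$, and $\Omega$ is cyclic
for $\widetilde M_x$. If $f$ is real and in $W_x$, then $\widetilde M_x\Omega$ is a core for
$\phi(f)$. The same holds with left and right exchanged.
\end{lemma}

\Proof We first show that the vectors $N^mj^a(g)\Omega$, $g$ in $W_x'$, are dense in
$\KK^a$. If $\xi\in\KK^a$ is orthogonal to them, the distribution
$T(g)=\la\xi,N^mj^a(g)\Omega\ra$ vanishes in $W_x'$. Its Fourier transform is a measure
carried by $0<E\le|p|$. Since only positive energies occur, $T$ vanishes in the whole half
plane $y<x$. Smear $T$ in time with a function whose Fourier transform has compact support
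in $(0,\infty)$. The result is supported on a half line, and its Fourier transform vanishes
near $p=0$, so it is zero. Hence $T=0$ and $\xi=0$.

Now let $X$ be a monomial in the fields, and let all test functions have compact support.
By \eqref{Hb} we can approximate $X\phi(f)\Omega$ by $Xj(g)\Omega=j(g)X\Omega$, with $g$ in
$W_x'$ and so far to the left that $j(g)$ commutes with $X$. Induction on the degree proves
the first claim.

For $\psi\in\DD$, the closure of $\widetilde M_x\psi$ reduces the fields in $W'_x$, so it
contains $\PP(W_x')\psi$. With $\psi=\Omega$ this gives cyclicity. With
$\psi=(\phi(f)\pm i)\Omega$ it shows that the closure of
$(\phi(f)\pm i)\widetilde M_x\Omega$ contains $(\phi(f)\pm i)\PP(W_x')\Omega$, which is
dense.\Halmos

\subsection{The modular group}

By Lemma \ref{lmRS}, $\Omega$ is cyclic and separating for $M_0$. Let $\Delta$ be the modular
operator and $\Lambda(\theta)=\Delta^{i\theta/2\pi}$. We use three known facts.
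\begin{itemize}
\item[(M1)] $\Lambda(\theta)$ fixes $\Omega$ and normalizes $M_0$ and $M_0'$. It depends only
on the real subspace $\VV=\overline{(M_0)_{sa}\Omega}$: one has $\Delta=S^*S$, where
$S(\psi+i\psi')=\psi-i\psi'$ for $\psi,\psi'\in\VV$ (Tomita--Takesaki, see \cite{BR,Lo}).
\item[(M2)] A von Neumann subalgebra of $M_0'$ which is normalized by $\Lambda$ and has
$\Omega$ as a cyclic vector equals $M_0'$ \cite{Ta}.
\item[(M3)] In $L^2(\pm p>0,|p|dp)$, let $\VV_\pm$ be the closure of the set of $\hat g$ with
real $g\in C_c^\infty(0,\infty)$. Its orthogonal complement for the form
${\rm Im}\la\cdot,\cdot\ra$ is the analogous space for $(-\infty,0)$. It is a standard
subspace, with modular group
$(\Delta^{i\theta/2\pi}\xi)(p)=e^{\pm\theta}\xi(e^{\pm\theta}p)$. This is the
Bisognano--Wichmann property of the free chiral current \cite{BSM,Lo}.
\end{itemize}

Let $\KK_{>x}$ and $\KK_{<x}$ be the closed real spans of the vectors $\phi(f)\Omega$ with
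real $f$ in $W_x$ and in $W_x'$.

\begin{lemma}\label{lmmod}
One has
\begin{equation}\label{Kw}
\KK_{>0}=\bigoplus_{a,\pm}L^2_\R\big(\pm s>0,\nu_a(ds)/|s|\big)\otimes\VV_\pm,
\end{equation}
and similarly for the other wedges. The group $\Lambda$ preserves $\KK_\pm$, and
\begin{equation}\label{dil}
(\Lambda(\theta)\xi)(p,s)=e^{\pm\theta}\xi(e^{\pm\theta}p,s),\qquad\xi\in\KK_\pm .
\end{equation}
\end{lemma}

\Proof The function $\hat f(p,sp)$ is the Fourier transform of $\int f(x+st,t)dt$. If $f$ is
in $W_0$ this is supported in $x>0$, because $|s|\le1$. This proves one inclusion.

For the other, let $g\in C_c^\infty(0,\infty)$ be real. Approximating $g(x)\delta^{(n)}(t)$
we find $s^{n+1}\widehat{g^{(n)}}\in\KK_{>0}$. If $T_b$ is the translation by $b>0$, then
$(1-T_b)^ng$ is the $n$-th derivative of a function in $C_c^\infty(0,\infty)$, and it tends
weakly to $g$ as $b\to\infty$. Hence $s^{n+1}\hat g\in\KK_{>0}$ for all $n\ge0$. The
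functions $s^{n+1}$ span a dense subspace of $L^2_\R(s\ne0,\nu_a/|s|)$, and \eqref{Kw}
follows.

The space $\VV$ contains $\KK_{>0}$, and by locality it is orthogonal to $\KK_{<0}$ for
${\rm Im}\la\cdot,\cdot\ra$. By (M3), the projection of $\VV$ on $\KK$ therefore lies in
$\KK_{>0}\subset\VV$. So $\VV$ is the direct sum of $\KK_{>0}$ and a subspace of $\KK^\perp$.
Now \eqref{dil} follows from (M1) and (M3).\Halmos

Let $\Gamma$ be the group generated by the $U(x,t)$ and the $\Lambda(\theta)$. The next lemma
lifts its properties from $\KK$ to the whole of $\HH$.

\begin{lemma}\label{lmlift}
One has $M_x'=\widetilde M_x$. For every $T\in\Gamma$:
\begin{itemize}
\item[(a)] for each $x$ there is $y$ with $TM_xT^*\subset M_y$;
\item[(b)] if $T\KK_{>x}\subset\KK_{>z}$, then $TM_xT^*\subset M_z$;
\item[(c)] if $T$ is the identity on $\KK$, then $T=1$.
\end{itemize}
\end{lemma}

\Proof We start with a criterion. Let $\mathcal M_2\subset\mathcal M_1$ be von Neumann
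algebras, and let $A$ be self-adjoint, affiliated with $\mathcal M_1$, with core
$\mathcal M_1'\Omega$. Suppose that $A_n\Omega\to A\Omega$ for some self-adjoint
$A_n\in\mathcal M_2$. Then $A_n\to A$ on the core, hence in the strong resolvent sense. So
$A$ is affiliated with $\mathcal M_2$.

Apply this to $A=\Lambda(\theta)\phi(f)\Lambda(-\theta)$, with $f$ in $W_y'$, $y\le0$, and
$\mathcal M_1=M_0'$. The space $M_0\Omega$ is a core for $A$ by Lemma \ref{lmRS} and (M1). By
Lemma \ref{lmmod}, $A\Omega\in\KK_{<y'}$ with $y'=ye^{-|\theta|}$. Therefore
\begin{equation}\label{geo}
\Lambda(\theta)\widetilde M_y\Lambda(-\theta)\subset\widetilde M_{ye^{-|\theta|}},
\qquad y\le0 .
\end{equation}
The case $y=0$ and (M2) give $\widetilde M_0=M_0'$, and by translation
$\widetilde M_x=M_x'$. Taking commutants in \eqref{geo} we get
$\Lambda(\theta)M_x\Lambda(-\theta)\subset M_{xe^{|\theta|}}$ for $x\le0$. So (a) holds for
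the generators of $\Gamma$, and hence for all its elements.

For (b), choose $y\le z$ with $TM_xT^*\subset M_y$, and then $x'\le x$ with
$T^*M_yT\subset M_{x'}$. Let $f$ be in $W_x$. The space $M_y'\Omega$ contains
$TM_{x'}'\Omega$, which is a core for $T\phi(f)T^*$. The criterion applies with
$\mathcal M_1=M_y$ and $\mathcal M_2=M_z$.

For (c), the operators $\phi(f)$ and $T\phi(f)T^*$ are affiliated with a common $M_y$ and
agree on $\Omega$. So they agree on $M_y'\Omega$, a core for $\phi(f)$, and they are equal.
Thus $T$ commutes with the fields and fixes $\Omega$.\Halmos

\subsection{Chiral translations and chiral fields}

\begin{proposition}\label{prU}
The group $\Gamma$ contains two commuting continuous groups
$U_\pm(x,t)=e^{i(H_\pm t-P_\pm x)}$ with $U=U_+U_-$, such that $U_\pm$ is trivial on
$\KK_\mp$. They satisfy
\begin{equation}\label{spec}
\Lambda(\theta)U_\pm({\bf b})\Lambda(-\theta)=U_\pm(e^{\pm\theta}{\bf b}),\qquad
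0\le H_\pm\le\pm P_\pm .
\end{equation}
\end{proposition}

\Proof For ${\bf b}\in\R^2$ put
$$U_+({\bf b})=\Lambda(\log2)\,U(\tfrac23{\bf b})\,\Lambda(-\log2)\,U(-\tfrac13{\bf b}),
\qquad U_-=UU_+^{-1}.$$
By \eqref{dil}, $U_+({\bf b})$ equals $U({\bf b})$ on $\KK_+$ and $1$ on $\KK_-$. All the
group relations in the statement hold on $\KK$, hence on $\HH$ by Lemma \ref{lmlift}(c).
Conjugating $H\ge0$ with $\Lambda(\theta)$ gives $e^\theta H_++e^{-\theta}H_-\ge0$ for all
$\theta$. So $H_\pm\ge0$.

The operator $T=U_\pm(1,\pm1)$ translates the components of $\KK_\pm$ to the right by
$1-|s|\ge0$. By Lemma \ref{lmlift}(b), $T\VV\subset\VV$. So $TS\subset ST$, and
$\|\Delta^{1/2}T\psi\|=\|\Delta^{1/2}\psi\|$ on the domain of $S$. We now argue as in
\cite{Bo,Wi}. By the three lines theorem,
$$\Lambda(\theta)T\Lambda(-\theta)=\exp\big(-ie^{\pm\theta}(P_\pm\mp H_\pm)\big)$$
extends analytically to $-\pi<{\rm Im}\,\theta<0$ with norm at most one. At $\theta=-i\pi/2$
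this says that $\pm P_\pm-H_\pm\ge0$.\Halmos

Put $\NN=1+P_+-P_-\ge N$ and $\EE=C^\infty(\NN)$.

\begin{proposition}\label{prF}
For $\phi\in\FF$ and $u\in\TT$ there are operators $\phi_\pm(u):\EE\to\EE$, linear and
continuous in $u$ and symmetric for real $u$, with the following properties. We write
$\phi_\pm(u,t)=e^{itH}\phi_\pm(u)e^{-itH}$.
\begin{itemize}
\item[(a)] $\phi(f)=\sum_\pm\int\phi_\pm(f(\cdot,t),t)\,dt$, and
$\phi_\pm(u)\Omega=1_{\pm s>0}\,s^n\hat u(p)\in\KK$.
\item[(b)] $\phi_\pm(u)$ commutes with $U_\mp$. Conjugation with $U_\pm(b,0)$ and with
$\Lambda(\theta)$ replaces $u(x)$ by $u(x-b)$ and by $u(e^{\mp\theta}x)$, respectively.
\item[(c)] $[\phi_+(u,t),\phi'_-(w,t')]=0$ always, and $[\phi_\pm(u),\phi'_\pm(w)]=0$ if $u$
and $w$ have disjoint compact supports.
\item[(d)] A polynomial in the $\phi_\pm(u,t)$, with compactly supported test functions, is
zero if it annihilates $\Omega$.
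\item[(e)] $\|\NN^{-1/2}\phi_\pm(u)\NN^{-1/2}\|\le C\|u\|_{L^2}$ and
$[\NN,\phi_\pm(u)]=\mp i\phi_\pm(u')$.
\end{itemize}
\end{proposition}

\Proof Call an operator {\it localized} if it has an adjoint on its domain and commutes with
some $\PP(W_x')$. By Lemma \ref{lmRS}, a localized operator is determined by its value on
$\Omega$.

Let $f$ be real and in $W_x$. For $b\ge0$ the operators
$A_b=U_\mp(b,0)\phi(f)U_\mp(b,0)^*$ are affiliated with $M_x$, by Lemma \ref{lmlift}(b). They
satisfy \eqref{Hb} uniformly in $b$, since $U_\mp$ commutes with $H$. By the Riemann--Lebesgue
lemma, $A_b\Omega$ tends weakly to the component of $\phi(f)\Omega$ in $\KK_\pm$. Moreover
$A_bX\Omega=XA_b\Omega$ for $X\in\PP(W_x')$. So the weak limit
$$\phi_\pm(f)=\lim_{b\to+\infty}A_b$$
exists on $C^\infty(H)$. It satisfies \eqref{Hb} and commutes with $\PP(W_x')$.

Each $T\in\Gamma$ preserves $C^\infty(H)$ by \eqref{spec}, and $T\phi_\pm(f)T^*$ is localized
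by Lemma \ref{lmlift}(a). Comparing values on $\Omega$, we find that $\phi=\phi_++\phi_-$, and
that $\phi_\pm$ commutes with $U_\mp$ and is covariant under $U_\pm$ and $\Lambda$.

Let $g$ be in $W_x'$, and let $g_b$ be its translate by $(b,0)$. Conjugating
$[\phi_+(f),\phi'(g)]=0$ with $U_-(b,0)$ gives
$$[\phi_+(f),\phi'_+(g)+\phi'_-(g_b)]=0,\qquad b\in\R .$$
By construction $\phi'_-(g_b)\to0$ weakly as $b\to+\infty$. So the two commutators vanish
separately. Every compactly supported function is of the form $g_b$. The same holds with the
signs exchanged, which proves the time smeared version of (c).

It remains to pass to sharp times. For $\psi,\psi'\in\EE$, the second bound in \eqref{Hb}
shows that $\la\psi',\phi_\pm(x,t)\psi\ra$ is a bounded function of $t$ with values in
$L^2(dx)$. So are its time derivatives, which are commutators with $H$. We can therefore set
$t=0$, and we get a form $\phi_\pm(u)$ satisfying (e). By \eqref{sob}, applied to $\NN$, it
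is an operator on $\EE$, continuous in $u\in\TT$. Properties (a)--(c) pass to the limit. The
polynomials in (d) are localized.\Halmos

\section{Equal Time Commutators}\label{sec4}

\subsection{The general form}

The first step is the argument of L\"uscher and Mack \cite{LM}. In this section the test
functions $u,w$ have compact support.

\begin{lemma}\label{lmLM}
For $\phi,\phi'\in\FF$,
\begin{equation}\label{LMf}
[\phi_\pm(u),\phi'_\pm(w)]=O_\pm(uw)+Z_\pm\int u'w\,dx .
\end{equation}
Here $O_\pm(w)$ and $Z_\pm$ are linear combinations of such commutators. The field $O_\pm$
transforms as in Proposition \ref{prF}(b) and has zero vacuum expectation. The operator
$Z_\pm$ commutes with $\Gamma$.
\end{lemma}

\Proof Take the sign $+$. The matrix elements of the commutator are distributions of uniformly
bounded order, supported on the diagonal. So the commutator is a finite sum
$\sum_nO_n(u^{(n)}w)$. The coefficients are unique, and they are found recursively by choosing
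$u=x^n$ near the support of $w$. By translation covariance
$\|O_n(w)\Omega\|^2=\int|\hat w|^2dm_n$, for a tempered positive measure $m_n$. By dilation
covariance
$$\|O_n(w)\Omega\|^2=\lambda^{2-2n}\int|\hat w(\lambda p)|^2\,m_n(dp),\qquad\lambda>0 .$$
Let $\lambda\to\infty$. We find $O_n(w)\Omega=0$ if $n\ge2$, or if $n=1$ and $\int w=0$.
Proposition \ref{prF}(d) gives \eqref{LMf}. The transformation laws follow from uniqueness.
The expectation of $O_0(w)$ is proportional to $\int w$ and dilation invariant, so it is
zero.\Halmos

\subsection{The Schwinger terms are numbers}

A scaling limit of an ergodic state could a priori be a mixture of phases, with $Z_\pm$ taking
different values in each. We exclude this by showing that the tilted Drude weights are averages
of microscopic observables.

\begin{lemma}\label{lmZ}
The operators $Z_\pm$ are multiples of the identity.
\end{lemma}

\Proof Let $\Omega'\in\HH$ be $\Gamma$-invariant and orthogonal to $\Omega$. We show that
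$\la\Omega',Z_\pm\Omega\ra=0$. Since $Z_\pm\Omega$ is $\Gamma$-invariant, it is then a multiple
of $\Omega$, and Proposition \ref{prF}(d) concludes.

\medskip\noindent{\it Step 1: the matrix elements between $\Omega'$ and $\Omega$.}
The projection of $\phi^a_\pm(u)\Omega'$ on $\KK^b$ lies in $\KK_\pm$, because it is invariant
under $U_\mp$. As a function of $u$ it commutes with translations, so it has the form
$m(p,s)\hat u(p)$. It also commutes with dilations, so $m$ does not depend on $p$. By the
continuity equation, the multiplier of $j^a$ is $s$ times that of $\rho^a$, when the latter
belongs to $\FF$. Hence there are complex measures $\nu'_{ab}$ on $0<|s|\le1$, with
$|s|\nu'_{ab}$ finite, such that for real $f,g$
\begin{equation}\label{nup}
\la\Omega',\phi^a(f)\phi'^b(g)\Omega\ra
=\int_{ps>0}\overline{\xi_f}\,\xi_g\,\frac{|p|\,dp}{2\pi}\frac{\nu'_{ab}(ds)}{|s|}.
\end{equation}
For the chiral fields the integral is restricted to $\pm s>0$.

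It suffices to prove that $\nu'_{ab}+\nu'_{ba}=0$. Indeed, for real $u,w$ the matrix element of
\eqref{LMf} is then a multiple of $\int_\R|p|\,\overline{\hat u}\,\hat w\,dp$. This form is not
local, so the multiple is zero.

Fix a real combination $q=\sum n_aq^a$, with density $\rho$ and current $j$, and put
$\nu'=\sum n_an_b\nu'_{ab}$. We must show that $\nu'=0$. The results of \S\ref{sec2} on currents
apply to $q$, and we use their notation.

\medskip\noindent{\it Step 2: a lattice identity.}
Fix a real $u\in C_c^\infty(\R)$ and $|\beta|<1$. Put $w_x=u((x+1)/\ell)-u(x/\ell)$ and
$$B^0=\rho_\ell(u),\qquad X=\sum_xw_x\int_0^{\beta x}j(x,t)\,dt,\qquad B^\beta=B^0+X .$$
Then $\dot B^\beta=\ell\sum_xw_xj(x,\beta x)$, so $B^\beta$ is a smeared charge on the line
$t=\beta x$. Fix an even $h\in C_c^\infty(-1,1)$ with $h\ge0$ and $\int h=1$. For
$0<T\le\ell$ let $A_T=\int h(t)A(0,Tt)\,dt$ denote the time average of an operator $A$. By the
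Leibniz rule,
\begin{equation}\label{id}
\Xi_T:=[X_T,\dot B^\beta_T+\dot B^0_T]
=[B_T^\beta,\dot B_T^\beta]-[B_T^0,\dot B_T^0]-i\big[H_\ell,[B_T^0,X_T]\big].
\end{equation}
We compare the vectors $\hat h(H_\ell)\Xi_T\Omega_\omega$ for fixed $T$ and for $T=\e\ell$.

\medskip\noindent{\it Step 3: fixed $T$.}
Put
$$A_x=\iint h(t)h(t')\sum_{y\le x}\big[\rho(y,\beta x+Tt),j(0,Tt')\big]\,dt\,dt' .$$
The total charge commutes with $j$. So, by \eqref{LR}, $\|A_x\|$ decays exponentially in both
directions. With $A=\sum_xA_x$, a summation by parts gives, in norm,
$$[B_T^\beta,\dot B_T^\beta]=-\ell\sum_{x,y}w_{x+y}w_yA_x(y,\beta y)
=-\frac1\ell\sum_yu'(y/\ell)^2A(y,\beta y)+O(1/\ell).$$
By the mean ergodic theorem, this operator applied to $\Omega_\omega$ converges to a vector
invariant under $e^{i(\beta H_\omega-P_\omega)}$. The operator $\hat h(H_\ell)$ converges
strongly to the projection on $H_\omega=0$. The resulting vector has $P_\omega=0$, so it is a
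multiple of $\Omega_\omega$. The same holds for $\beta=0$.

Next we claim that
\begin{equation}\label{zeta}
\|N_\ell^{-3/2}[B_T^0,X_T]\Omega_\omega\|\le C,
\end{equation}
uniformly in $\ell$ and $T\le\ell$. The commutator is an integral, of bounded total mass and
over bounded $t,t'$, of terms $[B^0(0,\ell t),j[w'](0,\ell t')]$ with $|w'_x|\le\ell|w_x|$. For
$t=t'$ such a term is bounded in norm, because $\|[B^0,j(x,0)]\|\le C/\ell$. The difference
$B'=B^0(0,\ell t)-B^0(0,\ell t')$ is a time integral of $\dot B^0$. By \eqref{jb},
$\fn{B'}+\fn{\dot B'}+\fn{j[w']}\le C$. Then $\|N_\ell^{1/2}B'N_\ell^{-3/2}\|\le C$ by
\eqref{sob}, and \eqref{zeta} follows.

So, by \eqref{id},
$$\hat h(H_\ell)\Xi_T\Omega_\omega=c_T\Omega_\omega+H_\ell\zeta_{\ell,T}+o(1),\qquad
\|N_\ell\zeta_{\ell,T}\|\le C .$$
Let $\Psi_T\in\widetilde\HH$ be the class of this sequence. Then $\|\Psi_T\|\le|c_T|+C$. The
vector $\Omega'$ is a limit of vectors $\psi\in\DD$ with $H\psi\to0$. Therefore
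\begin{equation}\label{orth}
\la\Omega',\Psi_T\ra=0,\qquad\la\Omega,\Psi_T\ra=c_T .
\end{equation}

\medskip\noindent{\it Step 4: $T=\e\ell$.}
Now $X_T$ and $\dot B^\beta_T$ are of the form $j_\ell(f)$, with test functions which converge in
$C_c^\infty(\R^2)$ as $\ell\to\infty$. The functions \eqref{onep} of $\dot B_T^\beta$ and $X_T$ are
$$\eta_\beta=s\,\widehat{u'}((1-\beta s)p)\,\hat h(\e sp)\qquad\hbox{and}\qquad
\frac{\eta_\beta-\eta_0}{isp}.$$
They are bounded in $C^\infty(H)$, uniformly in $\e$. By \eqref{jb}, $\fn{X_T}$ and
$\fn{\dot B_T^0}$ are bounded. So $\dot B^\beta_T=\dot B^0_T+i[H_\ell,X_T]$ is bounded after
multiplication by $N_\ell^{-3/2}$ on both sides. It follows that the classes $\Psi'_\e\in\HH$ of
the sequences $\hat h(H_\ell)\Xi_{\e\ell}\Omega_\omega$ are bounded uniformly in $\e$. By
\eqref{nup} and dominated convergence,
\begin{equation}\label{mom}
\la\Omega',\Psi'_\e\ra=2i\int_{ps>0}\frac{|\eta_\beta|^2-|\eta_0|^2}{s^2}\,\frac{dp}{2\pi}\nu'(ds)
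\ \xrightarrow[\e\to0]{}\ i\|u'\|_{L^2}^2\int\frac{\beta s}{1-\beta s}\,\nu'(ds).
\end{equation}

\medskip\noindent{\it Step 5: the intermediate frequencies do not contribute.}
By \eqref{jspec} and \eqref{tilt}, for a real, even and bounded $g$,
$$2\|H_\ell^{-1/2}g(H_\omega)\dot B^\beta\Omega_\omega\|^2
=\ell\int\frac{dp}{2\pi}\Big|\sum_xw_xe^{-ipx}\Big|^2\int g(E)^2\,\sigma^\beta_p(dE).$$
For $g=1$ this is bounded in $\ell$. Take $g(E)=\hat h(TE)-\hat h(\e\ell E)$, expand the square
and let $\ell\to\infty$. The term $\hat h(TE)^2$ gives
$\|u'\|^2_{L^2}\int\hat h(TE)^2\sigma_0^\beta(dE)$, which tends to $\|u'\|^2_{L^2}D(\beta)$ as
$T\to\infty$. By \eqref{vague}, the terms $\hat h(TE)\hat h(\e\ell E)$ and $\hat h(\e\ell E)^2$ give
$$\int\nu(ds)\int\frac{dp}{2\pi}\,|\widehat{u'}((1-\beta s)p)|^2\,\hat h(\e sp)^r,\qquad r=1,2 .$$
As $\e\to0$ these tend to the same number $\|u'\|^2_{L^2}D(\beta)$, by \eqref{Dbeta}. Hence
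\begin{equation}\label{small}
\|N_\ell^{-1/2}(\dot B^\beta_T-\dot B^\beta_{\e\ell})\Omega_\omega\|\to0,\qquad
\|N_\ell^{1/2}(X_T-X_{\e\ell})\Omega_\omega\|\to0,
\end{equation}
when first $\ell\to\infty$, and then $T\to\infty$ and $\e\to0$. For the second limit we used
$N_\ell X\Omega_\omega=(X-i\dot X)\Omega_\omega$, $\dot X=\dot B^\beta-\dot B^0$, and
$$\|N_\ell^{-1/2}(X_T-X_{\e\ell})\Omega_\omega\|
\le(T/\ell+\e)\,\|N_\ell^{-1/2}\dot X\Omega_\omega\| .$$
In the same way $\|N_\ell^{-1/2}\dot B^\beta_T\Omega_\omega\|$ and
$\|N_\ell^{1/2}X_T\Omega_\omega\|$ are bounded, uniformly in $\ell$ and $T$.

Let $Y_\ell$ be a product of unitaries $e^{i\phi_\ell(f)}$, with the $f$ in a wedge $W_x'$ far to
the left. Since $\fn{\dot\phi_\ell(f)}$ is bounded, Gronwall's inequality gives
$\|N_\ell^{1/2}Y_\ell^{\pm1}N_\ell^{-1/2}\|\le C_Y$. Let $A_1,A_2$ be real linear combinations of
the operators $X_T,\dot B^\beta_T,\dot B^0_T$. By \eqref{LR} they commute with $Y_\ell$ up to
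exponentially small errors. Moving $Y^*_\ell$ between the two factors, we get
$$|\la Y_\ell\Omega_\omega,[A_1,A_2]\Omega_\omega\ra|
\le2C_Y\|N_\ell^{1/2}A_1\Omega_\omega\|\,\|N_\ell^{-1/2}A_2\Omega_\omega\|+o(1).$$
A factor $\hat h(H_\ell)$ in front of the commutator only averages $Y_\ell$ over times at most
$\ell$, and the bound is unchanged. Let $Y$ be the limit of $Y_\ell$. By \eqref{small},
$\la Y\Omega,\Psi_T-\Psi_\e'\ra\to0$.

The choice $Y=1$ shows that $c_T$ is bounded, so both $\Psi_T$ and $\Psi'_\e$ are bounded. The
vectors $Y\Omega$ span a dense subspace of $\HH$, by Lemma \ref{lmRS}. Hence
$\la\Omega',\Psi_T-\Psi_\e'\ra\to0$. By \eqref{orth}, the limit in \eqref{mom} vanishes for all
$|\beta|<1$. So all the moments of $s\,\nu'(ds)$ vanish, and $\nu'=0$.\Halmos

The value of $Z_\pm$ is now found by taking the vacuum expectation of \eqref{LMf}. For the fields
$\phi^a,\phi'^b$, with exponents $n,n'$ in \eqref{onep},
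\begin{equation}\label{Zval}
Z_\pm=\pm i\,\delta^{ab}\int_{\pm s>0}s^{n+n'}\frac{\nu_a(ds)}{|s|}.
\end{equation}

\subsection{Ward Identities}

\begin{lemma}\label{lmW}
For the pair $(\phi,\phi)$ one has $O_\pm=0$. For the pair $(\rho^a,\phi^b)$, $a\in I$, one has
$O_\pm=i\epsilon^{abc}\phi^c_\pm$.
\end{lemma}

\Proof In the first case the commutator and $\int u'w$ are antisymmetric in $u,w$, while
$O_\pm(uw)$ is symmetric.

In the second case let $u=1$ near the support of $w$. On the lattice
$[\sum_xq^a_x,\phi^b]=i\epsilon^{abc}\phi^c$. Smear both fields over a short time, use \eqref{LR},
let $\ell\to\infty$, and remove the smearing. This gives
$$O_+(w)+O_-(w)=i\epsilon^{abc}\big(\phi^c_+(w)+\phi_-^c(w)\big).$$
So $\Theta(w)=O_+(w)-i\epsilon^{abc}\phi^c_+(w)$ commutes with $U_-$ and also with $U_+$. Hence
$\Theta(w)\Omega$ is a fixed vector times $\int w$. Its norm is invariant under dilations of $w$, so
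it vanishes. By Proposition \ref{prF}(d), $\Theta=0$.\Halmos

The resulting commutation relations extend to $u,w\in\TT$ by continuity.

\section{Bosonization and Quantization of the Level}\label{sec5}

\subsection{Proof of Theorem \ref{th2}}\label{sec51}

Proposition \ref{prF} gives the splitting and \eqref{vac}. Lemmas \ref{lmLM}--\ref{lmW} and
\eqref{Zval} give \eqref{ccr}. Each $u\in\TT$ is the sum of its positive and negative momentum parts,
which are again in $\TT$. By \eqref{vac}, one of the two resulting operators annihilates $\Omega$,
and so does the adjoint of the other. Commuting them to the two ends of a correlation lowers its
degree. For \eqref{ccr} this recursion is the Wick rule.

Under the hypothesis of the second part, $j_\pm(u,t)-j_\pm(u(\cdot+v_\pm t))$ annihilates $\Omega$,
so it is zero by Proposition \ref{prF}(d). All the correlations are then determined by $\nu_0$. Since
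every subsequence has the same limit, the whole sequence converges.\Halmos

\subsection{Proof of Theorem \ref{th3}}\label{sec52}

The constants $K$ and $k$ are finite by \eqref{bal}. The relations \eqref{KM} follow from Lemmas
\ref{lmLM}--\ref{lmW}, \eqref{Zval} and \eqref{bal}.

\medskip\noindent{\it Convergence.}
Let $A_\ell$ be one of the operators in \eqref{conv}, and $A_{\ell,\e}$ its average with weight $h$
over times of order $\e\ell$. By Lemma \ref{lmE}, $\fn{A_\ell}+\fn{\dot A_\ell}\le C$. Therefore
$$\fn{A_\ell-A_{\ell,\e}}\le C\e,\qquad\|N_\ell^{1/2}(A_\ell-A_{\ell,\e})N_\ell^{-3/2}\|\le C .$$
By the Cauchy--Schwarz inequality, $\|(A_\ell-A_{\ell,\e})N_\ell^{-3/2}\|\le C\sqrt\e$. So $A_\ell$
induces the sharp time operator $A$ on $\DD$. By Nelson's theorem $A$ is essentially self-adjoint
there, and Lemma \ref{lmexp} gives \eqref{conv} along the ultrafilter.

Let $\DD_0$ be the span of the monomials in the $\rho^a_\pm(u)$ applied to $\Omega$. The recursion of
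\S\ref{sec51} shows that its scalar product depends only on $K$ and $k$. The space $\DD_0$ is invariant
under $e^{ib\NN}$, so it is a core for $\NN$ in its closure. By Proposition \ref{prF}(e) and Nelson's
theorem, $A$ is essentially self-adjoint on $\DD_0$ in that closure. Hence the right side of
\eqref{conv} depends only on $K$ and $k$, and the limit exists without passing to a subsequence.

\medskip\noindent{\it Integrality.}
We use the standard $sl_2$ argument for affine algebras \cite{Kac}. Since $\omega$ is $SU(2)$ invariant,
$SU(2)$ acts on $\HH$, with generators $S^a$. It fixes $\Omega$, preserves $M_0$ and commutes with $U$. So
it commutes with $\Gamma$ and rotates the chiral fields. Polynomials in these fields applied to $\Omega$
lie in finite dimensional $SU(2)$ multiplets, so the $S^a$ are defined on them.

Write $J^a=\rho^a_+$, and let a superscript $\pm$ denote the combination $J^1\pm iJ^2$, and similarly for
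other triplets. Put
$$e(x)=\frac1{x+i},\qquad\mathsf E=S^+-2iJ^+(e),\qquad\mathsf E^*=S^-+2iJ^-(\bar e).$$
The function $\bar e$ has only negative momenta, so $\mathsf E^*\Omega=0$. We have
$\bar e-e=2i|e|^2$ and $i\int\bar e'e\,dx=\pi/2$. With these identities, \eqref{KM} gives
$$[\mathsf E^*,\mathsf E]=k-2S^3,\qquad[S^3,\mathsf E]=\mathsf E .$$
Let $\psi$ be a polynomial vector with $\mathsf E^*\psi=0$ and $S^3\psi=m\psi$. Then
\begin{equation}\label{norm}
0\le\|\mathsf E^n\psi\|^2=\|\psi\|^2\prod_{r=1}^nr\,(k-2m-r+1).
\end{equation}
For $\psi=\Omega$, this can hold for all $n$ only if $k$ is a non-negative integer.\Halmos

\subsection{Proof of Theorem \ref{th4}}

The bound $\kappa_a\le\chi_a$ is in \eqref{bal}. The inequalities \eqref{ineq} are the Cauchy--Schwarz
inequality $(\int\nu/|s|)^2\le\int\nu\int\nu/s^2$, in which equality means that $|s|$ is constant. Since
$\nu_3$ has mass $D_3$, we have $k=0$ exactly when $D_3=0$. The second part of the theorem then follows from
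the integrality of $k$.

Let $k=1$. Put $v_+=4\pi\nu_3((0,\infty))$ and $Y^a=j^a_+-v_+\rho^a_+$. By Lemma \ref{lmW} and \eqref{Zval},
$$[J^a(u),Y^b(w)]=i\epsilon^{abc}Y^c(uw),$$
with no Schwinger term. The vector $\psi=Y^+(e)\Omega$ therefore satisfies $S^3\psi=\psi$ and
$$\mathsf E^*\psi=-2Y^3(e+2i|e|^2)\Omega=-2Y^3(\bar e)\Omega=0 .$$
By \eqref{norm} with $n=m=1$ we get $(k-2)\|\psi\|^2\ge0$, so $\psi=0$. The components of $\psi$ in $\KK$ are
multiples of $1_{s>0}(s-v_+)\hat e(p)$. Hence the restriction of $\nu_3$ to $s>0$ is carried by $v_+$. The left
movers are treated in the same way, after the reflection $x\to-x$. By \eqref{bal},
$$\nu_3=\frac1{4\pi}\big(v_+\delta_{v_+}+|v_-|\delta_{v_-}\big),$$
which gives the values of $D_3$ and $\kappa_3$.

By Proposition \ref{prF}(d) we have $j^a_\pm=v_\pm\rho^a_\pm$ and
$\rho^a_\pm(u,t)=\rho^a_\pm(u(\cdot+v_\pm t))$ for $a=1,2,3$. So the proof of \eqref{conv} applies to spin
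densities at different times. Moreover every spin field can be rewritten at the time of a given charge field,
where the two commute by Lemma \ref{lmW} and \eqref{Zval}. Thus spin and charge fields commute at all times. The
recursion of \S\ref{sec51}, applied to the spin fields alone, proves the factorization.\Halmos

\appendix
\section{Gaussian Domination}\label{appA}

We prove Proposition \ref{pr5}. The tool is the following inequality \cite{DLS,FILS}. If $\vartheta$ is an
antilinear $*$-isomorphism between the two factors of a tensor product of matrix algebras, and $A,B,C_i,D_i$ belong
to the first factor, then
\begin{equation}\label{RP}
\big|{\rm Tr}\,e^{A+\vartheta B+\sum C_i\vartheta D_i}\big|^2
\le{\rm Tr}\,e^{A+\vartheta A+\sum C_i\vartheta C_i}\
{\rm Tr}\,e^{B+\vartheta B+\sum D_i\vartheta D_i}.
\end{equation}
Below, $H$ is the Hamiltonian on an even ring and $E_0$ is its lowest eigenvalue.

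\medskip\noindent{\it Case 1.}
Reflection positivity at half filling goes back to \cite{Li}. Multiply $a^-_{x,\sigma}$ by $i^x$, and make a
Jordan--Wigner transformation, with periodic boundary conditions for the resulting spin chain. Let
$\gamma^1,\dots,\gamma^4$ be the Majorana matrices of one site and $\gamma^5$ its parity. The hopping on a bond
becomes $-\frac\tau2\sum_r(i\gamma^r\gamma^5)\otimes\gamma^r$. The antilinear involution defined by
$\vartheta\gamma^r=i\gamma^r\gamma^5$ maps each $q^a$ to $-q^a$. So the on-site terms are $\vartheta$-invariant, and
the bond terms have the form $-\sum C_i\otimes\vartheta C_i$. For the Heisenberg chain the same is true with
$\vartheta$ equal to time reversal.

Add to $H$ the term $J\sum_x[h_x(q^a_x+q^a_{x+1})+h_x^2/2]$, with $a\ne0$. Applying \eqref{RP} across two opposite
bonds bounds the squared partition function by a product of two of the same type, in which $h$ vanishes on those
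bonds. The usual maximization argument \cite{DLS} shows that the partition function is largest at $h=0$. At zero
temperature this reads
\begin{equation}\label{GD}
H+J\sum_xh_x(q^a_x+q^a_{x+1})\ge E_0-\frac J2\sum_xh_x^2 .
\end{equation}
The same holds for $a=0$, with $J$ replaced by $2V(1)$.

\medskip\noindent{\it Case 2.}
Take periodic boundary conditions. As in \cite{KK}, let $\vartheta$ be complex conjugation followed by the exchange
of the two spin species. Up to a constant, the interaction is
$\frac U2\sum_x(n_{x\uparrow}-n_{x\downarrow})^2$ minus a sum of squares of real linear combinations of the $n_x-1$.
Replace $n_{x\uparrow}$ by $n_{x\uparrow}+h_x$ in the first sum. One application of \eqref{RP} gives
\begin{equation}\label{GD2}
H+2U\sum_xh_xq^3_x\ge E_0-\frac U2\sum_xh_x^2 .
\end{equation}
By symmetry the same holds for $q^1$ and $q^2$.

\medskip\noindent{\it Infinite volume.}
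Each of these bounds has the form $\omega(A^*[H,A]+A^*B_hA)\ge0$ for all local $A$, where $B_h$ is local if $h$ has
finite support. So it passes to the limit state, and there $H_\omega+B_h\ge0$. In a ground state representation the
commutant commutes with $H_\omega$ \cite{BR}. Hence the inequality holds in every state dominated by a multiple of
$\omega$, and therefore in almost every ergodic component.

Taking $h$ small and constant on a long interval shows that $\omega(q^a_0)=0$. Now choose
$h_x=u((x+\frac12)/\ell)/(2J\ell)$ in \eqref{GD}, or $h_x=u(x/\ell)/(2U\ell)$ in \eqref{GD2}, and multiply by $\ell$.
The perturbation becomes $\rho^a_\ell(u)+O(1/\ell)$ in norm, and we obtain \eqref{S} with the stated constants.

\medskip\noindent{\it The level.}
We have $D_3\le\hat F(0,0)=\omega([q_0^3,[\Phi(\{0,1\}),q_0^3]])$. The hopping contributes one quarter of minus the
kinetic energy per site, which is at most $\tau/\pi$. The exchange contributes
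$-\frac23J\,\omega({\bf q}_0\cdot{\bf q}_1)$, where ${\bf q}=(q^1,q^2,q^3)$. This is at most $J/3$, because
${\bf q}_0\cdot({\bf q}_{-1}+{\bf q}_1)\ge-1$. By Theorem \ref{th4}, $k^2\le4\pi^2D_3\chi_3$. In Case 1 this gives
$k^2\le\pi\tau/J+\pi^2/3$, which is less than $4$ if $J>5\tau$. In Case 2 it gives $k^2\le\pi\tau/U$, so that $k=0$
and $D_3=0$ if $U>\pi\tau$.\Halmos

\end{document}
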